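# Diverging Fluctuations in First-Passage Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In two dimensions, the passage time $T$ of first-passage percolation over distance $n$ has been known since 1995 to have variance at least of order $\log n$. In dimensions $d\ge3$ the known lower bound has remained a constant, and it has been open whether the fluctuations diverge at all.

We prove that they diverge in every dimension. If the i.i.d. weights have at most a subcritical atom at the bottom of their support, then $T$ falls in any given unit interval with probability $O((\log n)^{-\alpha})$, where $\alpha=\alpha(d)>0$. No moment assumption is needed. Under an exponential moment we obtain
$$\operatorname{Var}T\ \ge\ c\,e^{c(\log\log n)^2},$$
which exceeds every power of $\log n$. The same bounds hold for directed last-passage percolation, and hence for saturated tandem and fork-join queueing networks. The proof resembles a method from tandem queues: enlarge the state until a one-step renewal relation closes, and construct supersolutions inductively.

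## I. Introduction

The first-order behavior of first-passage percolation on $\mathbb Z^d$ is described by the shape theorem. When the edges carry i.i.d. non-negative weights, the minimal weight $T$ of a path from the origin to a point at distance $n$ grows linearly in $n$. The size of the fluctuations of $T$ is a central remaining question; see Auffinger, Damron and Hanson [1, Ch. 3].

The upper bounds hold in all dimensions. Kesten [15] proved that $c\le\operatorname{Var}T\le Cn$. The right side was improved to $Cn/\log n$ by Benjamini, Kalai and Schramm [3] for two-valued weights, and by Damron, Hanson and Sosoe [9] in general.

The diverging lower bounds are planar. For $d=2$, Newman and Piza [20] proved $\operatorname{Var}T\ge c\log n$ in every direction, and a polynomial bound in directions where the limit shape is curved. Pemantle and Peres [21] showed that $T$ is not tight for exponential weights. Fluctuation and small-ball bounds at the scale $\sqrt{\log n}$ were later obtained for broader classes of weights by Chatterjee [5], Damron, Hanson, Houdré and Xu [8], Bates and Chatterjee [2], and Elboim [11].

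These logarithmic bounds come from the series $\sum_k k^{-(d-1)}$, which converges when $d\ge3$. In those dimensions, divergence is known for other quantities, such as the deviation of the growing ball from the limit shape (Zhang [22]) and the non-random fluctuation (Nakajima [19]). For the variance we know of no general improvement of Kesten's constant. Any proof must use the geometry of the lattice, since on a regular tree with bounded weights the passage times to a level are tight (Dekking and Host [10]).

This paper settles the question. In every dimension $d\ge2$ we show that
$$\sup_t\ \mathbb P(t<T\le t+1)\le C(\log n)^{-\alpha}\tag{1}$$
without moment assumptions, and that
$$\sup_t\ \mathbb P(t<T\le t+1)\le C e^{-c(\log\log n)^2}\tag{2}$$
for light-tailed weights. For $d=2$, (2) also improves the logarithmic bounds above.

A related approach appears in the work of Ciucu and Mehri [6] on tandem queues, whose waiting time is a directed passage time. They replace the waiting time by a richer state that satisfies a closed renewal equation. They then relax the equation to an inequality and solve it queue by queue. Our argument has a similar structure for a different one-step operation, namely lowering one weight on the geodesic, and we run the induction over length scales. Each stage reduces the likelihood cost of the operation. Once the cost is small, the law of $T$ is nearly invariant under a shift, so it cannot be concentrated.

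We first prove (1) in §II, where the scales are fixed in advance. The general construction, with scales that adapt to the geodesic, gives (2) in §III. We then treat queueing networks in §IV and discuss an extension and an open problem in §V. The Appendix contains an auxiliary estimate and the proof for §III.

## II. Simplest Case: Fixed Scales

Let $d\ge2$. The edges of $\mathbb Z^d$ carry i.i.d. weights $\omega_e\ge0$ with law $\nu$, and $r$ is the minimum of the support of $\nu$. We assume
$$\nu(\{r\})<p_c,\tag{3}$$
where $p_c$ is the bond percolation threshold of $\mathbb Z^d$. Every continuous law satisfies (3).

A *path* is a finite self-avoiding nearest-neighbor path. Its *time* is the sum of its weights, and $|\pi|$ is its number of edges. Fix $n\ge3$ and a non-empty set $A\subset\{x:|x|_1\ge n\}$, for instance a point or a hyperplane. Let $T$ be the minimal time of a path from $0$ to $A$. Constants $c,C>0$ depend only on $d$ and $\nu$.

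Choose $\eta>0$ with $\nu([r,r+2\eta])<p_c$. A weight is *low* if it is at most $r+\eta$, and *high* if it exceeds $r+2\eta$. Let $p>0$ be the probability of a low weight.

We use one published estimate (Kesten [14, Prop. 5.8]; see also [1, Ch. 4]). If i.i.d. non-negative weights vanish with probability less than $p_c$, then for some $\rho\in(0,1)$ it is exponentially unlikely in $N$ that a path from a given vertex has at least $N$ edges and time below $\rho N$. Applied to the indicators of the high edges, it gives
$$\mathbb P(\text{some path from $v$ with $N$ edges has fewer than $\rho N$ high edges})\le Ce^{-cN}.\tag{4}$$
In particular, the minimum defining $T$ is almost surely attained.

### A. A representation by paths and lowering moves

Enumerate the edges as $e_1,e_2,\dots$. Compare paths first by time, and break ties by the smaller value of $\sum_{e_k\in\pi}2^{-k}$. Let $\gamma=\gamma(\omega)$ be the best path from $0$ to $A$.

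Call $\pi$ *taut* in $\omega$ if it is the best among the paths with the same endpoints and at most $|\pi|$ edges. We use three properties.

* **(P1)** The path $\gamma$ is taut, and so is every sub-path of a taut path. Indeed, substituting a better sub-path and erasing loops would give a better path that is no longer.
* **(P2)** Lowering a weight on a taut path keeps it taut, and lowering a weight on $\gamma$ does not change $\gamma$. Indeed, no competitor gains more than the path itself.
* **(P3)** At most $(2\ell+1)^d$ taut paths with $\ell$ edges start at a given vertex, since there is at most one for each endpoint.

Let $B(v,\ell)$ be the set of edges with both ends within $\ell^1$-distance $\ell$ of $v$. A function $f(\omega,\pi)$ is *local* if it depends on $\omega$ only through the weights in $B(v,|\pi|)$, where $v$ is the first vertex of $\pi$. Tautness is local.

A *rule* is a family of measurable functions $a_e(\omega,\pi)\ge0$, $e\in\pi$, such that:

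* $a_e$ vanishes unless $\pi$ is taut and $\omega_e$ is high;
* $a:=\sum_e a_e$ takes only the values $0$ and $1$.

The rule *serves* $\pi$ in $\omega$ if $a(\omega,\pi)=1$. It then selects $e$ with probability $a_e$ and resamples $\omega_e$ conditionally on being low. This move transforms a density $f\ge0$ into
$$Kf(\omega,\pi)=\frac1p\sum_{e\in\pi:\ \omega_e\text{ low}}\ \int_{s\text{ high}}(a_ef)(\omega^{e,s},\pi)\,\nu(ds),\tag{5}$$
where $\omega^{e,s}$ is $\omega$ with the weight of $e$ replaced by $s$. We call these $\omega^{e,s}$ the *preimages* of $\omega$.

Exchanging the roles of $s$ and $\omega_e$ gives, for each fixed $\pi$,
$$\mathbb E\,Kf(\cdot,\pi)=\mathbb E\,(af)(\cdot,\pi)\le\mathbb E f(\cdot,\pi).\tag{6}$$
By (P2), $Kf$ vanishes unless $\pi$ is taut. If the rule and $f$ are local, so is $Kf$.

We say that the rule has *cost* at most $h$ if $K1\le e^h$ for all $(\omega,\pi)$.

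The *basic rule* on paths with $\ell$ edges serves the taut paths having more than $\rho\ell/2$ high edges, and selects a high edge uniformly. It is local. By (5), its cost is at most
$$h_0:=\log\frac{2}{p\rho}.$$

### B. Generic construction of bounds

The next theorem reduces (1) and (2) to finding rules of small cost.

**Theorem 1 (Generic Bound).** *Suppose that a rule has cost at most $h$ and serves $\gamma$ with probability at least $1-\varepsilon$. Then $G(t):=\mathbb P(T\le t)$ satisfies*
$$G(t)\le e^hG(t-\eta)+\varepsilon\qquad\text{for all }t.\tag{7}$$
*Consequently, $\mathbb P(t-\eta<T\le t)\le e^h-1+\varepsilon$.*

*Proof.* Let $f(\omega,\pi)=\mathbf 1\{\gamma(\omega)=\pi,\ T(\omega)\le t\}$. By (6),
$$\sum_\pi\mathbb E\,Kf(\cdot,\pi)=\mathbb P(T\le t,\ \gamma\text{ is served})\ge G(t)-\varepsilon.$$
If $Kf(\omega,\pi)>0$, then $\pi$ is the best path in some preimage of $\omega$, and there its time is at most $t$. By (P2), $\gamma(\omega)=\pi$ and $T(\omega)\le t-\eta$. Since $Kf\le K1\le e^h$, the left side is at most $e^hG(t-\eta)$. ∎

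Rules for long paths will be assembled from rules for short ones. The *$\ell$-blocks* $\pi_1,\pi_2,\dots$ of a path $\pi$ are its consecutive sub-paths of $\ell$ edges, counted from the first vertex. A shorter remainder is ignored.

Let $v_k$ be the first vertex of $\pi_k$. The *overlap* of $\pi$ is the largest number of the sets $B(v_k,\ell)$ that contain a common edge of $\mathbb Z^d$. It does not depend on $\omega$, and it is at most $(2\ell+1)^d$.

**Lemma 2 (Assembly).** *Consider a local rule of cost at most $h_0$ on paths with $\ell$ edges, with operator $K$. Let $u$ be a local function with values in $[0,1]$ that vanishes on unserved paths, and let $0<h'\le h_0$. For paths of overlap at most $m$, define*
$$Z(\omega,\pi)=\frac{1}{2e^{h_0}m}\sum_k\big[e^{h'}u-Ku\big](\omega,\pi_k)\;-\;1.\tag{8}$$
*Then $Z$ is local, and changing one weight changes it by at most $1$. Moreover, on these paths there is a local rule of cost at most $h'$ that serves $\pi$ exactly when $\pi$ is taut and $Z>0$.*

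*Proof.* Each summand in (8) lies in $[-e^{h_0},e^{h_0}]$, and one weight affects at most $m$ summands. This proves the claims about $Z$.

Fix $\pi$, and put $U(\omega)=\sum_ku(\omega,\pi_k)$ and $V(\omega)=\sum_kKu(\omega,\pi_k)$. When $\pi$ is taut and $Z>0$, we have $U>0$. We then select block $k$ with probability $u(\omega,\pi_k)/U(\omega)$ and apply the given rule to it. Let $K'$ be the operator of this new rule.

If $\pi$ is served in a preimage $\tilde\omega$ of $\omega$, then
$$e^{h'}U(\tilde\omega)>V(\tilde\omega)+2e^{h_0}m\ge V(\omega).$$
If $V(\omega)=0$, then $K'1(\omega,\pi)=0$. Otherwise, inserting this bound on the denominator in (5) gives
$$K'1(\omega,\pi)\le\frac{e^{h'}}{V(\omega)}\sum_kKu(\omega,\pi_k)=e^{h'}.\qquad∎$$

We thus seek a bounded function $u$ that satisfies
$$Ku\le e^{h'}u\tag{9}$$
after summation along the path, with some room to spare. To verify this we use the fact that a path cannot collect too many rare local events.

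**Lemma 3 (Rare Events along Paths).** *Let $Y_v\in[0,1]$ depend only on the weights in $B(v,\ell)$, and let $\mathbb EY_v\le R^{-d}$ for all $v$, where $R\ge1$ is an integer. Fix a vertex $v_0$ and $n\ge R$. Except with probability $2(2\ell+1)^de^{-n/R}$, every path $\pi$ from $v_0$ with at least $n$ edges satisfies*
$$\sum_{v\in\pi}Y_v\le C_d\,\ell^d\,|\pi|/R,$$
*where $C_d$ depends only on $d$.*

This is a finite-range version of the greedy lattice animal bounds of Cox, Gandolfi, Griffin and Kesten [7] and Martin [18]. Appendix A contains a proof.

### C. The inequality (9) vs. related work

Kingman [16] bounded the waiting time of a single queue by exhibiting a function that satisfies its renewal equation with an inequality. Ciucu and Mehri [6] extended this to tandems by passing to the joint law of the underlying nested random walks. There the inequality has polynomial-exponential solutions, built one queue at a time.

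The pair $(\omega,\pi)$ plays the role of their enlarged state. The effect of lowering a weight cannot be described in terms of $T$ alone, but by (P2) it is closed on such pairs. Our solutions of (9) are exponentially weighted sums of iterates of $K$, and the error is a polynomial in the scale times a decaying exponential.

The two methods are similar, but no theorem of [6] is used. Two features are new. First, (9) is required only along the path. Second, each solution defines a new operator, to which the construction is applied again.

Modifying weights along a geodesic goes back to van den Berg and Kesten [4]. Counting preimages is the multi-valued map principle familiar from self-avoiding walks [17]. Deducing fluctuations from a cheap change of measure underlies [21], [5] and [11].

### D. Existence of poly-log bounds

Set
$$\kappa=2d(d+4),\qquad b=4d+16,\qquad \alpha=\frac{\log\big(3d/(3d-1)\big)}{\log b}.$$

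**Theorem 4 (Poly-Log Bounds).** *Assume (3). For all $n\ge3$, all $A$ as above, all $t\in\mathbb R$ and all $y\ge1$,*
$$\mathbb P(t<T\le t+y)\le Cy(\log n)^{-\alpha}.$$

The mechanism is as follows. After $J$ moves of cost $h$, the density is at most $M=e^{hJ}$. By (P3) and (6), its total mass per vertex stays polynomial in the block length. Lemma 3 then shows that its average along any path is only about $M^{1-1/d}$. Hence the moves are cheaper along a path than the bound $h$ suggests. On a tree this fails, because the number of endpoints is exponential.

*Proof.* An *$(L,h)$-rule* is a local rule of cost at most $h$ on the paths with $L$ edges, with the following property. For each $v$, with probability at least $1-L^{-\kappa}$, it serves every taut path with $L$ edges from $v$. By (4), the basic rule is an $(L,h_0)$-rule for all large $L$.

*Step 1: Reducing the cost.* Let $L$ be large, depending only on $d$ and $h_0$. Suppose that an $(L,h)$-rule exists with $L^{-1/2}\le h\le h_0$. We construct a local rule on all paths with at least $L^b$ edges such that:

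* its cost is at most $h':=(1-\frac1{3d})h$;
* for each $v$ and each $n\ge L^b$, with probability at least $1-n^{-\kappa}$, it serves every taut path from $v$ with at least $n$ edges.

Define
$$\beta=\Big(1-\frac1{2d}\Big)h,\qquad J=\Big\lceil\frac{\kappa\log L}{h}\Big\rceil,\qquad M=e^{hJ}.$$
Then $L^{d+4}\le M^{1/(2d)}\le e^{h_0}L^{d+4}$.

On paths with $L$ edges, let $f_0$ be the indicator of tautness and let $f_j=K^jf_0$. These functions are local. The cost bound, (6) and (P3) give
$$f_j\le e^{hj},\qquad\sum_{\pi\text{ from }v}\mathbb Ef_j(\cdot,\pi)\le(2L+1)^d.\tag{10}$$

Our candidate supersolution is
$$F=\sum_{j=0}^{J-1}e^{-\beta j}f_j.$$
It is at least $1$ on taut paths. Since $J\le\kappa\sqrt L\log L+1$, we also have $F\le JM^{1/(2d)}\le L^{d+5}$. Shifting the index of summation gives
$$KF\le e^\beta\big(F+e^{-\beta J}f_J\big).\tag{11}$$

Fix the starting vertex and $n\ge L^b$. We apply Lemma 3 twice, with $\ell=L$.

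* Take $Y_v=\max_{\pi\text{ from }v}f_J(\omega,\pi)/M$ and $R=\lfloor M^{1/d}/(2L+1)\rfloor$. This is allowed by (10), and $M^{1/d}/(6L)\le R\le L^{2d+8}$.
* Take $Y_v$ to be the indicator that some taut path with $L$ edges from $v$ is unserved, and $R=L^{2d+8}$. Here $R^{-d}=L^{-\kappa}$.

In both cases $R\le\sqrt n$. The two conclusions therefore hold together, except with probability $4ne^{-\sqrt n}\le n^{-\kappa}$.

On this event, consider a taut path $\pi$ from the starting vertex with $N\ge n$ edges and $q=\lfloor N/L\rfloor$ blocks. The blocks are taut by (P1). Using $e^{-\beta J}M=M^{1/(2d)}$, we obtain
$$\begin{aligned}\sum_ke^{-\beta J}f_J(\omega,\pi_k)&\le 6C_dL^{d+1}M^{-1/(2d)}N\le 6C_dL^{-3}N\le q/L,\\ \sum_k\big(F(1-a)\big)(\omega,\pi_k)&\le L^{d+5}\cdot C_dL^{d}\,N/L^{2d+8}\le q/L.\end{aligned}\tag{12}$$

Let $S=\sum_kF(\omega,\pi_k)$, so that $S\ge q$. Note that $K(Fa)=KF$ and $h'=\beta+h/(6d)$. By (11) and (12),
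$$\begin{aligned}\sum_k\big[e^{h'}Fa-K(Fa)\big](\omega,\pi_k)&\ge e^\beta S\Big[\Big(1+\frac h{6d}\Big)\Big(1-\frac1L\Big)-1-\frac1L\Big]\\&\ge\frac SL\ \ge\ \frac{L^{b-2}}2.\end{aligned}$$
The second inequality uses $h\ge L^{-1/2}$.

For large $L$, the last expression exceeds $2e^{h_0}(2L+1)^dL^{d+5}$. Lemma 2, with $u=Fa/L^{d+5}$ and $m=(2L+1)^d$, therefore gives the required rule.

*Step 2: Iterating over scales.* Fix a large $L_0$ and put
$$L_i=L_0^{\,b^i},\qquad h_i=\Big(1-\frac1{3d}\Big)^ih_0=h_0\Big(\frac{\log L_0}{\log L_i}\Big)^{\alpha}.$$
Then $h_i\ge L_i^{-1/2}$ for all $i$. By Step 1 and induction, an $(L_i,h_i)$-rule exists for every $i$.

Suppose that $L_{i+1}\le n<L_{i+2}$, and apply Step 1 to the $(L_i,h_i)$-rule. Since $\gamma$ is taut and has at least $n$ edges, it is served with probability at least $1-n^{-\kappa}$. The cost is at most $h_{i+1}\le C(\log n)^{-\alpha}$.

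Theorem 1 now bounds the probability of any interval of length $\eta$. Covering $(t,t+y]$ by $\lceil y/\eta\rceil$ such intervals proves the claim. The case $n<L_1$ is absorbed in $C$. ∎

**Corollary 5 (Divergence of Fluctuations).** *Assume (3). For all large $n$ and all $t$,*
$$\mathbb P\big(|T-t|\ge c(\log n)^\alpha\big)\ge\tfrac12.$$
*In particular, $\operatorname{Var}T\ge c(\log n)^{2\alpha}$, and no centering makes $T$ tight along any sequence $n\to\infty$.*

*Proof.* Apply Theorem 4 to the interval of length $(\log n)^\alpha/(2C)$ centered at $t$. ∎

## III. General Case: Adaptive Scales

Each stage in §II raises the scale to a fixed power and reduces the cost by a fixed factor. It is more efficient to make many small reductions, each at the scale where the geodesic allows it.

**Theorem 6 (Bounds beyond Every Power of the Logarithm).** *Assume (3), and that $\mathbb Ee^{s\omega_e}<\infty$ for some $s>0$. For all $n\ge3$, all $A$ as above, all $t$ and all $y\ge1$,*
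$$\mathbb P(t<T\le t+y)\le Cy\,e^{-c(\log\log n)^2}.$$
*Consequently, $\operatorname{Var}T\ge c\,e^{c(\log\log n)^2}$ for large $n$.*

Suppose that the usable blocks have density $e^{-w}$ along $\gamma$. A pigeonhole argument finds some $\Delta$ for which the cost can be reduced by a fraction of order $\Delta\log w/w$, while the density drops only by a factor $e^{-\Delta}$. Summing these reductions up to $w\asymp\log n$ gives the exponent $(\log\log n)^2$.

We can no longer afford the crude overlap bound $(2\ell+1)^d$ at each stage. The moment assumption is used only to control the overlap. The proof is in Appendix B.

## IV. Queueing Networks

Attach i.i.d. real weights $\omega_x$ to the vertices of $\mathbb Z^d$. For $x\in\mathbb Z_+^d$, let $D(x)$ be the largest total weight of a path from $0$ to $x$ with steps in the positive coordinate directions.

For non-negative weights, $D(x)$ is the departure time of job $x_1$ from server $(x_2,\dots,x_d)$ in a saturated fork-join array. In this array a server starts a job once it has finished the previous job and all its upstream neighbors have released the current one. The case $d=2$ is the tandem of queues (Glynn and Whitt [12]).

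**Theorem 7 (Directed Models).** *Suppose that the weights are unbounded above, or that their essential supremum has probability less than $1/d$. Let $A$ be a non-empty subset of $\{x\in\mathbb Z_+^d:|x|_1=n\}$. Then $\max_{x\in A}D(x)$ satisfies the bounds of Theorem 6, with no moment assumption.*

*Proof.* Use directed paths only, and assign to a path the weights of its vertices other than the first. The omitted weight $\omega_0$ is an independent summand, so restoring it cannot increase the largest probability of an interval of given length. Let $B(v,\ell)$ be the ball of vertices, and break ties by enumerating vertices.

Choose $s_0$ and $\eta>0$ with
$$q_0:=\mathbb P(\omega_x>s_0)<1/d,\qquad\mathbb P(\omega_x>s_0+\eta)>0.$$
Minimize the sum of the weights $-\omega_x$. Let $\{\omega_x\le s_0\}$ play the role of "high" and $\{\omega_x>s_0+\eta\}$ the role of "low".

The probability in (4) is at most $d^N\sum_{k<\rho N}\binom Nk q_0^{N-k}$, which is exponentially small when $\rho$ is small. Properties (P1)–(P3) hold for weights of either sign, since directed paths form no loops.

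Finally, the blocks of a directed path start on levels $\ell$ apart, so the overlap is at most $3$. No path is then crowded in the sense of Appendix B, and that proof applies without the moment assumption. ∎

## V. Extensions and Open Problems

### A. Larger atoms

When $r>0$, the planar result of [20] only requires $\nu(\{r\})$ to be below the oriented bond percolation threshold. Theorem 6 extends to this range for $A=\{x\}$ and $n=|x|_1$.

To see this, choose $\eta$ so that high weights have positive probability. The proof in Appendix B uses (4) for three purposes:

1. the best path exists;
2. a path with $N$ edges has time at least $cN$;
3. a positive fraction of the edges of $\gamma$ are high.

The first two are automatic when $r>0$. For the third we use the single-edge case of Jacquet's pattern theorem [13]. Under the present assumptions, except with probability $Ce^{-cn}$, every geodesic from $0$ to $x$ has at least $cn$ edges whose weights lie in a given set of positive $\nu$-measure. The exponential moment gives $|\gamma|\le T/r\le Cn$ outside an event of similar probability, and the third statement follows.

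### B. Power laws

Our bounds fall short of the predicted polynomial growth of the variance. The loss comes from the factor $(2\ell+1)^d$ in (P3), which counts all taut paths rather than those that long geodesics actually use. Whether $\operatorname{Var}T\ge n^c$ in every dimension is not settled here.

## VI. Conclusions

The fluctuations of first-passage and directed last-passage percolation diverge in every dimension. For first-passage percolation with light-tailed weights, and for the directed model, they exceed every power of $\log n$.

The proof uses neither planarity nor curvature of the limit shape. It relies on a renewal inequality for weight-lowering moves, whose cost can be reduced from scale to scale because the lattice has polynomial volume growth.

## Appendix A. Proof of Lemma 3

Tile $\mathbb Z^d$ by cubes of side $R$. For a path with $N\ge n$ edges, let $k=\lceil N/R\rceil$. Record the cubes containing its vertices number $0,R,\dots,(k-1)R$.

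Consecutive recorded cubes coincide or touch. Every vertex of the path lies in a recorded cube or in a cube touching one. The path is therefore contained in one of at most $3^{dk}$ deterministic sets, each with at most $3^dkR^d$ vertices.

Split $\mathbb Z^d$ into its $(2\ell+1)^d$ residue classes modulo $2\ell+1$. Within a class the $Y_v$ are independent, and $\mathbb Ee^{Y_v}\le\exp(2R^{-d})$. Let $C'=2\cdot3^d+d\log3+1$. By Markov's inequality, the sum over one class within one of the sets exceeds $C'k$ with probability at most $3^{-dk}e^{-k}$.

A union bound over the sets, the classes and all $k\ge n/R$ gives the stated probability. Outside this event, the sum along the path is at most $(2\ell+1)^dC'k\le2\cdot3^dC'\ell^dN/R$. ∎

## Appendix B. Proof of Theorem 6

Let $c_0=1/(144\kappa)$. Fix a large integer $w_0$, and then take $n$ large. For integers $w\ge w_0$, put
$$g(w)=h_0\exp\big(-c_0(\log^2w-\log^2w_0)\big),\qquad J(w)=\lceil\kappa w/g(w)\rceil.$$
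Both $1/g(w)$ and $J(w)$ are at most $e^{\log^2w}$, and $g(w)J(w)\le2\kappa w$. For $1\le\Delta\le w$,
$$\frac{c_0\,g(w)}{2w}\le g(w)-g(w+\Delta)\le3c_0\,g(w)\,\frac{\Delta\log w}{w}.\tag{13}$$

*Step 1: A deterministic family of rules.* A *scheme of level $w$* consists of:

* a length $\ell\le e^w$;
* a local rule of cost at most $g(w)$ on the paths with $\ell$ edges;
* a local function $Z$ that changes by at most $1$ when one weight changes, such that every taut path with $Z>0$ is served.

Write $g=g(w)$ and $J=J(w)$. Call a path with $\ell$ edges *safe* if it is taut and $Z>J$. Define
$$u_j=e^{-gj}K^j\mathbf 1\{\text{safe}\},\qquad0\le j\le J.$$
These functions are local and take values in $[0,1]$, and $Ku_j=e^gu_{j+1}$ for $j<J$.

If $u_j>0$, then the path is taut and $Z>J-j$. Hence $u_j$ vanishes on unserved paths. By (6) and (P3),
$$\sum_{\pi\text{ from }v}\mathbb Eu_J(\cdot,\pi)\le(2\ell+1)^de^{-\kappa w}.\tag{14}$$

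The *root* scheme has level $w_0$ and length $\ell=w_0^2$. It uses the basic rule, and its $Z$ is the number of high edges minus $\rho\ell/2$.

A scheme of level $w$ has one *child* for each choice of integers
$$w'\in[w+2\sqrt w,\,2w],\qquad0\le j<J,\qquad\ell'=2^i\ell\le e^{w'}\quad(i\ge0).$$
The child has level $w'$ and length $\ell'$. Call a path with $\ell'$ edges *crowded* if the overlap of its $\ell$-blocks exceeds $w'^2$. On uncrowded paths, the child's rule and function $Z$ come from Lemma 2 with $u=u_j$, $h'=g(w')$ and $m=w'^2$. On crowded paths both are zero.

We consider only the root and its descendants. Let
$$W=\Big\lfloor\frac{\log n}{8(d+4)}\Big\rfloor.$$
A scheme of level $w$ has at most $e^{2\log^2w}$ children, and each generation increases $\sqrt w$ by at least $1/2$. The number of schemes of level at most $4W$ is therefore at most
$$\exp\big(C\sqrt W\log^2W\big)\le n^{1/8}.$$

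*Step 2: A likely event.* Let $N=|\gamma|\ge n$. We claim that, with probability $1-O(1/n)$, the following hold.

* **(a)** The path $\gamma$ has at least $\rho N$ high edges.
* **(b)** For every scheme of level $w\le2W$, the sum of $u_J$ over the $\ell$-blocks of $\gamma$ is at most $e^{-2w}N$.
* **(c)** For every non-root scheme of level $w'\le2W$ and length $\ell'$, at most $e^{-2w'}N$ of the $\ell'$-blocks of $\gamma$ are crowded.

Statement (a) follows from (4).

For (b), apply Lemma 3 with $Y_v=\max_{\pi\text{ from }v}u_J(\omega,\pi)$ and $R=\lceil e^{(d+3)w}\rceil\le\sqrt n$. The bound (14) is at most $R^{-d}$, and $C_d\ell^d/R\le e^{-2w}$. The failure probability is at most $2ne^{-\sqrt n}$ for each scheme.

For (c), suppose that a taut crowded path with $\ell'$ edges starts at $v$, and let $\ell$ be the parent's length. The path contains vertices $z,z'$ with $|z-z'|_1\le2\ell$ that are joined by a sub-path of at least $w'^2\ell$ edges. By (P1), the time of this sub-path is at most that of a fixed lattice path from $z$ to $z'$ with at most $2\ell$ edges.

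Hence one of two events occurs. Either the sub-path has fewer than $\rho w'^2\ell$ high edges, or the fixed path has time at least $2\eta\rho w'^2\ell$. For given $z,z'$, each has probability at most $Ce^{-cw'^2}$, by (4) and by Chernoff's bound respectively.

There are at most $(2e^{w'}+1)^{2d}$ pairs $(z,z')$. So a taut crowded path starts at $v$ with probability at most $e^{-\kappa w'}$. Lemma 3 now gives (c) in the same way as (b). A union bound over the schemes proves the claim.

In Steps 3 and 4 we work on this event. Call a scheme of level $w$ *abundant* if at least $e^{-w}N$ of the $\ell$-blocks of $\gamma$ are safe.

The root is abundant. Indeed, by (a), at least $\rho N/(4\ell)-1$ blocks have $3\rho\ell/4$ or more high edges. These blocks are safe because $J(w_0)<\rho w_0^2/4$.

*Step 3: Finding a supersolution.* Consider an abundant scheme of level $w\le2W$. We show that there are $j$ and $w'$, in the ranges allowed for a child, such that
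$$\sum_k\big[e^{g(w')}u_j-Ku_j\big](\omega,\gamma_k)\ \ge\ e^{\sqrt w/2}\,e^{-w'}N.\tag{15}$$

Put
$$x_j=\sum_ku_j(\omega,\gamma_k),\qquad\varphi_j=\log\frac{x_0}{x_j},\qquad\psi_j=\max(\varphi_j,\sqrt w),\qquad\Delta_j=\lceil2\psi_j\rceil,$$
with $\varphi_j=\infty$ if $x_j=0$. Abundance and (b) give $\varphi_J\ge w$.

We claim that some $j<J$ satisfies
$$\psi_j\le w^{3/4}\qquad\text{and}\qquad\varphi_{j+1}-\varphi_j\ge2\big(g-g(w+\Delta_j)\big).\tag{16}$$
Suppose not. Since $\Delta_j\le3\psi_j$, (13) and induction on $j$ give
$$\psi_j\le\sqrt w\,\Big(1+18c_0\,g\,\frac{\log w}{w}\Big)^j\le w^{1/2+36c_0\kappa}=w^{3/4}\qquad(j\le J).$$
This contradicts $\varphi_J\ge w$.

Take $j$ as in (16), and let $w'=w+\Delta_j$ and $g'=g(w')$. Then $2\sqrt w\le\Delta_j\le w$. The left side of (15) equals
$$e^{g'}x_j-e^gx_{j+1}\ \ge\ x_j\big(1-e^{-(g-g')}\big)\ \ge\ c\,x_j\,g/w,$$
by (16) and (13). Moreover,
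$$x_j\ge e^{-w-\Delta_j/2}N\ge e^{\sqrt w}e^{-w'}N.$$
Since $1/g\le e^{\log^2w}$, (15) follows when $w_0$ is large.

*Step 4: Passing to a child.* We show that an abundant scheme of level $w<W$ has an abundant child. Take $j$ and $w'\le2W$ from Step 3, and let $z_k\le e^{h_0}$ be the summands in (15).

Scan the blocks from left to right. End the current run of blocks whenever its sum of $z_k$ first reaches $\Theta:=e^{\sqrt w/4}$, and start a new run. A completed run has sum between $\Theta$ and $2\Theta$. The unfinished run has sum less than $\Theta$. By (15), the number of completed runs is at least
$$Q:=\tfrac14\,\Theta\,e^{-w'}N.$$
At least $Q/2$ of them have at most $2N/Q\le e^{w'}$ edges.

Split each of these short runs into dyadic groups, that is, into $2^i\ell$-blocks of $\gamma$. At most $2w'$ sizes are possible, and the decomposition into maximal groups uses each size at most twice. So each short run contains a group whose sum is at least
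$$\frac{\Theta}{4w'}>2e^{h_0}w'^2\big(J(w')+1\big).$$

One size $\ell'$ accounts for at least $Q/(4w')\ge2e^{-w'}N$ of the selected groups. By (c), at least $e^{-w'}N$ of them are uncrowded. By (P1) and (8), these are safe for the child indexed by $(w',j,\ell')$. That child is abundant.

Starting from the root and repeating, we reach an abundant scheme with level in $[W,2W]$.

*Step 5: One rule for the whole geodesic.* The scheme just found depends on $\omega$, so we combine all the candidates.

Let $I$ be the set of triples consisting of a scheme with level in $[W,2W]$ and parameters $j,w'$ allowed for its children. Then $|I|\le n^{1/8}$ by Step 1. For each $i\in I$, apply Lemma 2 to all paths with at least $n$ edges, taking $u=u_j$, $h'=g(w')$ and $m=(2\ell+1)^d$. This gives a function $Z_i$ and a rule $a^{(i)}$ of cost at most $g(W)$.

On the event of Step 2, inequality (15) shows that some $i\in I$ satisfies
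$$Z_i(\omega,\gamma)\ge\frac{e^{-4W}n}{2e^{h_0}(3e^{2W})^d}-1\ge\sqrt n.$$

Let $\theta_i=\max(Z_i,0)$ and $\Sigma=\sum_i\theta_i$. On taut paths with $\Sigma\ge\sqrt n$, use the rule $a^{(i)}$ with probability $\theta_i/\Sigma$. Serve no other path. This defines a rule that serves $\gamma$ with probability $1-O(1/n)$.

To bound its cost, fix $\pi$ and let $\tilde\omega$ be a preimage of $\omega$ in which $\pi$ is served. Each $\theta_i$ differs by at most $1$ between $\omega$ and $\tilde\omega$, so
$$\frac{\theta_i(\tilde\omega)}{\Sigma(\tilde\omega)}\le\Big(1+\frac{2|I|}{\sqrt n}\Big)\frac{\theta_i(\omega)+1}{\Sigma(\omega)+|I|}.$$
The fractions on the right do not depend on $\tilde\omega$, and they sum to $1$ over $i$. By (5), the cost is at most
$$g(W)+\frac{2|I|}{\sqrt n}\le Ce^{-c(\log\log n)^2}.$$

Theorem 1 gives the interval bound, with small $n$ absorbed in $C$. The variance bound follows as in Corollary 5. ∎
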